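\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pd}{\partial}
\newcommand{\cd}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title[Collapsing singularity models in immersed MCF]{Collapsing singularity models in immersed mean convex mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $2\le n\le 9$, the Grim hyperplane is the only collapsing convex ancient solution which can model a singularity of a compact, immersed, mean convex mean curvature flow in $\R^{n+1}$. Every limit flow is therefore either convex and noncollapsing or the product of $\R^{n-1}$ with a flow of plane curves. In particular, flying wings are never singularity models in these dimensions, and the type-II models in $\R^3$ are the bowl and the Grim plane. The proof combines an exscribed curvature estimate for immersed solutions with a rigidity theorem for the eikonal equation that governs the edge of a thin region.
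\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X:M^n\times[0,T)\to\R^{n+1}$, $n\ge2$, be a maximal solution of mean curvature flow,
\begin{equation}\label{MCF}\tag{MCF}
\pd_tX=-H\nu\,,
\end{equation}
on a compact manifold. We always assume that it is \emph{mean convex}, $H>0$, and we allow it to have self-intersections. We write $A$ for the second fundamental form and $\kappa_1\le\dots\le\kappa_n$ for its eigenvalues.

A \emph{limit flow} is a smooth, complete, connected solution on $(-\infty,0]$ which is a smooth pointed limit of rescalings $\lambda_i(X(\cdot,t_i+\lambda_i^{-2}t)-x_i)$ with $\lambda_i\to\infty$. An ancient solution is \emph{convex} if $H>0$ and its time slices are the embedded boundaries of convex open sets $\Omega_t$. It is then \emph{noncollapsing} if $\Omega_t$ has an inscribed ball of radius $1/H$ at each boundary point, and \emph{collapsing} otherwise.

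\subsection{Singularity models}

The pinching estimates of Huisken \cite{Hu84} and Huisken--Sinestrari \cite{HS99} were unified and sharpened by Langford \cite{La17}. They hold for immersed solutions and show that limit flows satisfy $A\ge0$. Apart from products of $\R^{n-1}$ with flows of plane curves, limit flows are thus convex, and the question becomes which convex ancient solutions occur.

The noncollapsing ones were classified by Brendle--Choi \cite{BC19} and Angenent--Daskalopoulos--\v Se\v sum \cite{ADS20} in $\R^3$, and by Bamler--Lai \cite{BaLa} in all dimensions. The collapsing ones lie in slabs \cite{Wa11,BLL}, and there are many of them. Besides the \emph{Grim hyperplane} (the Grim Reaper times $\R^{n-1}$), there are the translators known as flying wings or $\Delta$-wings \cite{Wa11,HIMW}, the ancient pancakes \cite{BLT1}, and solutions modelled on polytopes \cite{BLT3}.

Embedded mean convex flows have no collapsing limits \cite{Wh00,Wh03,ShWa09,An12}. Immersed ones do: a large torus over a curve that forms a cusp produces the Grim hyperplane (see \cite{BLL}). The closest result to ours is due to Bourni, Langford and Lynch \cite{BLL} (see also \cite{BN}), who excluded collapsing limits when $\kappa_1+\dots+\kappa_{n-1}>0$. They show that every collapsing solution is asymptotic to a Grim hyperplane, which this hypothesis forbids. For surfaces the hypothesis is convexity, and in no dimension does their argument apply once the Grim hyperplane is permitted. We show that it is the only exception.

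\begin{thm}\label{thm:main}
Let $2\le n\le9$ and let $X:M^n\times[0,T)\to\R^{n+1}$ be a compact, immersed, mean convex solution of \eqref{MCF}. Then every convex limit flow is either noncollapsing or a Grim hyperplane. Every limit flow which is not the product of $\R^{n-1}$ with a flow of plane curves is convex and noncollapsing.
\end{thm}

Hamilton's rescaling of a type-II singularity yields a non-flat translating limit flow \cite{HS99}. These limits can now be listed.

\begin{cor}\label{cor:typeII}
For $2\le n\le9$, every non-flat translating limit flow is either noncollapsing or a Grim hyperplane. For $n=2$, it is either the bowl or the Grim plane.
\end{cor}
\begin{proof}
The only non-flat translating curve is the Grim Reaper, and the only noncollapsing translator in $\R^3$ is the bowl \cite{Wa11,BC19}.
\end{proof}

The proof of Theorem \ref{thm:main} rests on the following two results.

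\subsection{The exscribed curvature}

Since $H>0$, the map $X$ is a local diffeomorphism of $\cN:=M\times(0,T)$ into $\R^{n+1}$. With the pulled back metric, $\cN$ is a flat manifold in which the flow is embedded. Inscribed balls in $\cN$ may run into the singular time, but exscribed balls lie in the past. We let $\rho$ denote the curvature of the largest exscribed ball in $\cN$ (see \S\ref{sec:prelims} for the precise definition).

\begin{thm}\label{thm:exscribed}
For each $n\ge2$ there is $q<\infty$ with the following property. For any compact, immersed, mean convex solution of \eqref{MCF} there is $C<\infty$ such that
\[
\rho\le\e H+\exp(C\e^{-q})\quad\text{on }M\times[T/2,T)\text{ for all }\e\in(0,1]\,.
\]
\end{thm}

For embedded flows, and with an unspecified constant, this is due to Brendle \cite{Br15}. We follow his argument and that of \cite{La17}, keeping track of the dependence on $\e$, which we need. An auxiliary flat manifold was also used in \cite{LM} to prove noncollapsing for Alexandrov immersed flows.

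\subsection{Ancient fronts}

From far away, a collapsing solution looks like two sheets joined along an edge. Where the gap between the sheets is $v$, the edge moves with speed $\pi/v$ (cf. \cite{BLT1,BLT3}), so its arrival time solves an eikonal equation. In an immersed flow the gap can vary, and far from the edge the sheets can cross.

To describe the limiting problem, let $U:\R^n\to(-\infty,0]$ be locally Lipschitz, with $\cH:=\{U<0\}\neq\emptyset$, and let $v>0$ be smooth on $\cH$. A \emph{ray} is a unit speed curve $\gamma:[0,\infty)\to\cH$ with $(U\circ\gamma)'=-v\circ\gamma$. We call $(U,v)$ an \emph{ancient front} if $|DU|\le v$ on $\cH$ and a ray starts at every point of $\cH$.

\begin{thm}\label{thm:front}
Let $(U,v)$ be an ancient front in $\R^n$.
\begin{enumerate}
\item If $n\le9$ and $v\le C(1+|x|^2)$, then $\sup_\cH\Delta v\ge0$.
\item Suppose that $v$ lies below each of its tangent planes on all of $\cH$. Then, for each ray $\gamma$,
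\[
U(x)\le U(\gamma(0))\quad\text{whenever}\quad(x-\gamma(0))\cdot\gamma'(0)\ge0\,.
\]
Moreover, either $v$ is constant or all rays have the same initial direction.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} is deduced as follows. The edge of a collapsing solution other than the Grim hyperplane is made of at least two fronts moving in different directions. We follow them outwards in scale and backwards in time, and show that they persist until the gap ceases to be nearly constant. At that scale we obtain an ancient front. Part (2) of Theorem \ref{thm:front} gives a contradiction if the additive constant in Theorem \ref{thm:exscribed} is negligible there, and part (1) does so if it is not.

The dimension restriction is used only in part (1). The second variation argument proving it fails for $n\ge10$: the function $v=x_1^2-\frac18(x_2^2+\dots+x_n^2)$ then has $\Delta v<0$, while the positive $x_1$-axis is a stable geodesic of $v^2|dx|^2$. We do not know whether Theorem \ref{thm:main} holds for $n\ge10$, and we do not classify the flows of plane curves which appear in it.

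\section{Preliminaries}\label{sec:prelims}

By the maximum principle and scaling, we may assume that $H\ge1$ and $|A|\le CH$. Let $u:\cN\to(0,T)$ be the time coordinate, so that $Du=-\nu/H$.

A \emph{lift} of a subset of $\R^{n+1}$ is a continuous right inverse of $X:\cN\to\R^{n+1}$ over it. Two lifts of a connected set which agree at one point coincide. Since $M$ is compact, the lift of a segment can be continued for as long as $u$ stays in a compact subset of $(0,T)$. Over an open set with a lift, the level sets of $u$ form a properly embedded solution of \eqref{MCF}, to which the avoidance principle applies.

Set $\rho_0:=8/T$. For $z\in\cN$ with $u(z)\ge T/2$, we define $\rho(z)$ to be the least $k\ge\rho_0$ such that $\exp_z$ maps the open ball
\[
\{\zeta\in\R^{n+1}:2\,\zeta\cdot\nu(z)>k|\zeta|^2\}
\]
into $\{u<u(z)\}$. We call this ball, placed at $X(z)$ and lifted by $\exp_z$, the \emph{exscribed ball} at $z$. Its diameter is at most $T/4$, so it stays away from the initial time.

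\begin{lem}\label{lem:rho}
The function $\rho$ is continuous and $\rho\le CH$. On the open set $\{\rho>\max(\rho_0,-\kappa_1)\}$ it is locally Lipschitz and semiconvex in space, and, with $W:=(\rho\,\mathrm I+A)^{-1}$,
\begin{align}
(\pd_t-\Delta)\rho&\le|A|^2\rho-2\langle W\cd\rho,\cd\rho\rangle\,,\label{eq:rho1}\\
\pd_t\rho&\le\tfrac12H|W\cd\rho|^2+\langle W\cd\rho,\cd H\rangle\label{eq:rho2}
\end{align}
in the sense of distributions.
\end{lem}
\begin{proof}
The lift of the exscribed ball at $z$ extends to its closure, and hence to a slightly larger ball, in which the flow is embedded. Near $z$, the function $\rho$ is the maximum of $\rho_0$ and the usual exscribed curvature of this embedded flow,
\[
\sup_yk(x,y)\,,\qquad k(x,y):=\frac{2(y-x)\cdot\nu_x}{d^2}\,,\quad d:=|y-x|\,.
\]
The regularity statements and \eqref{eq:rho1} are local and are known for embedded flows; see \cite{Br15}, or \cite[Lemma 2.10]{La17} with the orientation reversed. The inequality \eqref{eq:rho1} also holds in the viscosity sense. Since $(\pd_t-\Delta)H=|A|^2H$, and since $\rho\le CH$ wherever $\rho=\max(\rho_0,-\kappa_1)$, the maximum principle gives $\rho\le CH$ everywhere.

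The inequality \eqref{eq:rho2} is also from \cite{Br15}. At a point $x$ of differentiability, the first derivatives of $\rho$ are those of $k(\cdot,y)$, where $y$ is a second point of contact. There $\nu_y=\nu_x-\rho(y-x)$ and $2d^{-2}(y-x)=\rho\nu_x+W\cd\rho$. Hence
\begin{align*}
\pd_t\rho&=2d^{-2}\big(H_x\,\nu_x\cdot\nu_y-H_y+(y-x)\cdot\cd H\big)\\
&\le\tfrac12H\big(|W\cd\rho|^2-\rho^2\big)+\langle W\cd\rho,\cd H\rangle\,.\qedhere
\end{align*}
\end{proof}

We will use three known facts about convex ancient solutions.
\begin{enumerate}
\item[(a)] The arrival time of a convex ancient solution is concave, and the solution is collapsing if and only if $\bigcup_t\Omega_t$ is a slab \cite{Wa11,BLL}.
\item[(b)] There is a compact, convex, rotationally symmetric ancient solution in $\R^n\times(-\frac\pi2,\frac\pi2)$, the \emph{pancake}, which shrinks to the origin at time zero and has radius $-t+(n-1)\log(-t)+O(1)$ as $t\to-\infty$ \cite{BLT1}.
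\item[(c)] The only noncompact convex ancient solutions in the plane are the Grim Reapers \cite{BLT2}.
\end{enumerate}

\section{Proof of Theorem \ref{thm:exscribed}}

We work on $[T/2,T)$. In this section, $c$ and $C$ depend only on the flow, and $q$ depends only on $n$ and may increase from line to line. Given a locally Lipschitz function $G\le CH$ and constants $\e\in(0,1)$ and $0\le K\le C$, set
\[
f=f_\sigma:=\big((G/H-\e)H^\sigma-K\big)_+\,.
\]

\begin{lem}\label{lem:sup}
Let $\gamma\in(0,\frac12)$. Suppose that
\begin{equation}\label{eq:Lp}
(\pd_t-\Delta)f_\sigma^p\le CpH^3f_\sigma^{p-1}\quad\text{and}\quad\int f_\sigma^p\,d\mu\le C^p
\end{equation}
whenever $p\ge\gamma^{-1}$ and $0<\sigma\le\gamma p^{-1/2}$. Then $G\le\e H+CH^{1-c\gamma^2}$.
\end{lem}
\begin{proof}
Put $p=C_1\gamma^{-2}$, $\sigma=1/p$, $p'=(n+1)(p-1)$ and $\sigma'=\sigma+3/(p-1)$. If $C_1=C_1(n)$ is large, then \eqref{eq:Lp} applies to both pairs. Since $H\ge1$, we have $H^3f_\sigma^{p-1}\le f_{\sigma'}^{p-1}$.

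Let $\Phi$ be the backward heat kernel centred at a point of the flow at time $t$. Huisken's monotonicity formula \cite{Hu90} gives $\int\Phi\,d\mu_s\le C$, and so $\int\Phi^{1+1/n}d\mu_s\le C(t-s)^{-1/2}$. Its weighted form and H\"older's inequality now bound $f_\sigma^p$ at that point by
\[
C^p+Cp\int_{T/2}^t\|f_{\sigma'}^{p-1}\|_{L^{n+1}}\|\Phi\|_{L^{1+1/n}}\,ds\le C^p\,.\qedhere
\]
\end{proof}

We first estimate $\kappa_1$. Let $\Gamma_+$ be the cone of nonnegative endomorphisms. Take $K=0$ and $G=\dist(A,\Gamma_+)^2/(2L_0H-|A|)$, where $|A|\le L_0H$. It is shown in \cite[\S3]{La17} that
\begin{gather*}
(\pd_t-\Delta)f\le\sigma|A|^2f-\gamma_1f\frac{|\cd A|^2}{H^2}+2|\cd f|\frac{|\cd H|}H\,,\\
\gamma_2\int f^p|A|^2\le p^{3/2}\int f^{p-2}|\cd f|^2+2p^{1/2}\int f^p\frac{|\cd A|^2}{H^2}\,.
\end{gather*}
The constants $\gamma_1,\gamma_2$ depend on $\e$ only through lower bounds, on $\{G\ge\e H\}$, for the normalized values of
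\[
|A\otimes\cd A-\cd A\otimes A|^2\quad\text{and}\quad|A\otimes A^2-A^2\otimes A|^2\,;
\]
see \cite[Lemma 2.1 and Proposition 2.7]{La17}. Consider the compact semialgebraic set where $|A|=|\cd A|=1$, $H\ge0$ and $\cd A$ is totally symmetric. There the first polynomial vanishes only if $A$ has rank one, and the second only if the nonzero eigenvalues of $A$ are equal. In either case $A\in\Gamma_+$. The \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} therefore gives $\gamma_1,\gamma_2\ge c\e^q$.

By Young's inequality, \eqref{eq:Lp} holds for $p\ge C/\gamma_1$ and $\sigma\le c\gamma_1\gamma_2p^{-1/2}$. Applying Lemma \ref{lem:sup} with a multiple of $\e^2$ in place of $\e$, we obtain
\begin{equation}\label{eq:convexity}
-\kappa_1\le\tfrac\e2H+KH^{1-\sigma_0},\qquad\sigma_0=c\e^q,
\end{equation}
for some $K\ge\rho_0$ independent of $\e$.

Now take $G=\rho$, with this $K$ and $\sigma\le\sigma_0$. On $\{f>0\}$ we have $\rho>\rho_0$ and $\frac\e2H\le\rho+\kappa_i\le CH$, so Lemma \ref{lem:rho} applies. Let $\mathfrak d\ge0$ be the right side of \eqref{eq:rho1} minus the left side, and put $Q:=(|\cd\rho|^2+|\cd H|^2)/H^2$. Differentiating $f$ and using $f\le CH^\sigma$ gives
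\begin{gather*}
\e\frac{|\cd H|}H\le\frac{|\cd\rho|}H+C\frac{|\cd f|}f\,,\\
(\pd_t-\Delta)f\le\sigma|A|^2(f+K)+2|\cd f|\frac{|\cd H|}H-cf\frac{|\cd\rho|^2}{H^2}-cf\frac{\mathfrak d}H\,.
\end{gather*}
Hence, for $p\ge C\e^{-2}$,
\begin{equation}\label{eq:fp}
\begin{split}
(\pd_t-\Delta)f^p\le{}&-\tfrac12p^2f^{p-2}|\cd f|^2-c\e^2pf^pQ\\
&-cpf^p\frac{\mathfrak d}H+\sigma p|A|^2f^{p-1}(f+K)\,.
\end{split}
\end{equation}
This implies the first inequality in \eqref{eq:Lp}. By \eqref{eq:rho2}, $\mathfrak d\ge\Delta\rho+|A|^2\rho-C\e^{-2}HQ$. Integrating by parts,
\[
\int f^p\frac{\mathfrak d}H\ge\e\int f^p|A|^2-p^{3/2}\int f^{p-2}|\cd f|^2-C(p^{1/2}+\e^{-2})\int f^pQ\,.
\]
Since $\mathfrak d\ge0$, we may lower its coefficient in \eqref{eq:fp} from $cp$ to $c'\e^4p^{1/2}$, with $c'$ small. For $\sigma\le c''\e^5p^{-1/2}$ this yields
\[
\frac d{dt}\int f^p\,d\mu\le pK^p\int|A|^2\,d\mu\,.
\]
As $\iint H^2\,d\mu\,dt$ is bounded by the initial area, the second inequality in \eqref{eq:Lp} follows. Lemma \ref{lem:sup} gives $\rho\le\e H+CH^{1-c\e^q}$, which implies the theorem.\qed

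\section{Proof of Theorem \ref{thm:front}}

Since $|DU|\le v$, each ray minimizes $\int v\,ds$ among curves in $\cH$. It is therefore smooth, and its unit tangent $E$ satisfies $(vE)'=Dv$. Primes denote derivatives with respect to arc length along the ray.

\subsection*{Part (1)}
Suppose that $\Delta v\le-c<0$. Sum the second variations in the directions $\phi\,e_j$ over an orthonormal basis of $\R^n$. For $\phi\in C_c^\infty(0,\infty)$, this gives
\[
0\le\int\big(\phi^2\Delta v+2v'\phi\phi'+(n-1)v\phi'^2\big)\,ds\,.
\]
Use $n-1\le8$ and substitute $v=w^2$, $\phi=w^{-1/2}\chi$. The terms in $w'^2$ cancel, leaving
\[
c\int\frac{\chi^2}w\le\int\big(8w\chi'^2-4w'\chi\chi'\big)=\int w\big(12\chi'^2+4\chi\chi''\big)\,.
\]
We have $w\le Cs$ for $s\ge1$. Take $\chi(s)=\chi_0(R^{-1}\log s)$ with $0\neq\chi_0\in C_c^\infty(0,1)$. As $R\to\infty$, the left side tends to infinity and the right side stays bounded. This is a contradiction.

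\subsection*{Part (2)}
Let $x\in\cH$. If $Dv(x)\ne0$, move from $x$ in the direction $-Dv(x)$. While we remain in $\cH$, we have $0<v\le v(x)-s|Dv(x)|$. So we leave $\cH$ by the time $s=v(x)/|Dv(x)|$, and integrating $|DU|\le v$ gives
\begin{equation}\label{eq:gold}
|Dv|\le g:=\frac{v^2}{2|U|}\,.
\end{equation}
(This is the comparison of a catenoid with Goldschmidt's pair of discs.)

Along a ray, put $\sigma(s):=\int_0^sds/v$. Since $v$ grows at most linearly, $\sigma\to\infty$. By \eqref{eq:gold},
\[
\frac{d}{d\sigma}\log g=2(v'-g)\le0\,.
\]
So $g$ is bounded, and hence so are $v/|U|$ and $|Dv|/v$. If $g\to0$, then $v'\to0$. Otherwise $\int(v')_-\,d\sigma\le\int(g-v')\,d\sigma<\infty$. In both cases
\begin{equation}\label{eq:average}
\int_0^R(v')_-\,d\sigma=o(R)\quad\text{as }R\to\infty\,.
\end{equation}

Fix a small vector $h$ and consider the curve $\gamma+\phi h$, where $\phi:=1-\sigma/R$ and $0\le\sigma\le R$. Where this curve lies in $\cH$, we have $v(\gamma+\phi h)\le v+\phi\,Dv\cdot h\le2v$. Also $|E+\phi'h|\le1+\phi'E\cdot h+\frac12\phi'^2|h|^2$. Using $Dv=(vE)'$, we find
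\begin{align*}
v(\gamma+\phi h)\,|E+\phi'h|\le{}&v+(\phi\,vE\cdot h)'+\frac{|h|^2}{R^2v}\\
&-\frac\phi R\Big(\frac{v'}v(E\cdot h)^2+\frac12\big((E\cdot h)^2\big)'\Big)\,.
\end{align*}
Integrate this back from $\sigma=R$, where the curve meets $\gamma$. By \eqref{eq:average} and an integration by parts,
\[
U(\gamma+\phi h)\le U(\gamma)-\phi\,vE\cdot h+o(1)
\]
uniformly as $R\to\infty$, for as long as the curve stays in $\cH$. Since $v/|U|$ is bounded and $h$ is small, the right side is negative, so the curve never leaves $\cH$. Letting $R\to\infty$, we obtain
\[
U(\gamma(0)+h)\le U(\gamma(0))-v(\gamma(0))\,\gamma'(0)\cdot h\,.
\]
A ray starts at every point, so $U$ is concave along segments in $\cH$. Along a half-line from $\gamma(0)$ in a direction $h$ with $h\cdot\gamma'(0)\ge0$, it is therefore nonincreasing, and the half-line stays in $\cH$. This is the first claim.

It follows that every tangent plane of $v$ is positive on the half-space determined by any ray. So $Dv(x)$ is a nonnegative multiple of $\gamma'(0)$ for all $x$ and all $\gamma$. Either all rays have the same initial direction, or $Dv\equiv0$. In the latter case $v$ is constant, since it lies below all of its tangent planes.\qed

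\section{Thin regions}\label{sec:thin}

From now on, we suppose that $\{\pd\Omega_t\}_{t\le0}$ is a collapsing convex limit flow which is not a Grim hyperplane. Write points of $\R^{n+1}$ as $(x,y)\in\R^n\times\R$; all balls $B_r$ below lie in $\R^n$. After a rigid motion, a dilation and a backward shift of time, the limit sweeps out $\{|y|<\frac\pi2\}$ and $0\in\Omega_0$.

We work with the $i$-th rescaled flow, for $i$ large, and suppress the index. With $\delta:=\lambda_i^{-1}\to0$,
\begin{equation}\label{eq:scaled}
H\ge\delta\,,\quad|A|+\rho\le CH\,,\quad\rho\le\e H+\delta\exp(C\e^{-q})\,.
\end{equation}
The lifts we construct stay within distance $O(\delta^{-1/2})$ of the base point. There $u\ge-O(\delta^{-3/2})$, whereas \eqref{eq:scaled} holds back to time $-c\delta^{-2}$. So the initial time never obstructs a lift. Constants do not depend on $i$.

\subsection{Coordinates}

By \eqref{eq:scaled}, $\rho\to0$ on compact subsets of the limit flow, so arbitrarily long outward normal segments lift into the past. The normal rays from $\pd\Omega_0$ thus define lifts $\iota$ on domains which exhaust $\R^{n+1}\setminus\overline\Omega_0$. By uniqueness, they agree with the lifts given by the convergence of the flows, and with those along normal segments from $\pd\Omega_t$. Hence
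\begin{equation}\label{eq:iota}
u\circ\iota\to u_\infty\quad\text{locally uniformly in }\R^{n+1}\setminus\overline\Omega_0\,,
\end{equation}
where $u_\infty$ is the arrival time of the limit, with $u_\infty=-\infty$ outside the slab.

We choose the vertical direction to suit the largest possible scale. Call $r$ \emph{admissible} if, after a rotation about the origin which moves the $y$-axis through an angle of at most $\frac1{10}$, the sets
\begin{equation}\label{eq:layers}
B_r\times(2,4)\quad\text{and}\quad B_r\times(-4,-2)
\end{equation}
have lifts into $\{u<-r\}$ which agree with $\iota$ at $(0,\pm3)$. The supremum $\Lambda$ of the admissible radii is finite, and $\Lambda\to\infty$ by \eqref{eq:iota}. We use coordinates which are admissible for $r=\Lambda/2$. The angle of tilt tends to zero, since otherwise the sets \eqref{eq:layers} would enter the slab at points where $u\circ\iota$ stays bounded. So, along a subsequence, everything above holds in these coordinates.

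Let $a\to\infty$ slowly, and put $\ell_0:=a^4$ and $z^\pm:=\iota(0,\pm a)$. We say that $(x,y)$ is \emph{covered from above at time $t$} if the solid triangle with vertices $(0,a)$, $(x,a)$, $(x,y)$ lifts into $\{u<t\}$ with $(0,a)\mapsto z^+$. All these lifts are given by $\exp_{z^+}$. Covering from below is defined in the same way, using $-a$ and $z^-$.

We call $x\in\R^n$ \emph{open} if the broken path
\[
(0,a)\to(x,a)\to(x,-a)\to(0,-a)
\]
lifts to a path from $z^+$ to $z^-$ in $\{u<0\}$. The open points form an open set $\mathcal O$, and the vertical segments give a lift of $\mathcal O\times[-a,a]$. We use it to regard $u$ as a function there. If $x\in\mathcal O$ and $(x,y)$ is covered at time $t$, then $u(x,y)<t$. Define the \emph{opening time}
\[
\tau(x):=\max_{|y|\le a}u(x,y)\quad\text{for }x\in\mathcal O\,,\qquad\tau(x):=0\quad\text{otherwise}\,.
\]
Since $0\in\Omega_0$, we have $\tau(0)=0$.

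\subsection{The speed of the edge}

The first part of the next lemma is a sharp form, for our setting, of White's expanding hole argument \cite{Wh00}. It makes no assumption about other sheets of the immersion.

\begin{lem}\label{lem:speed}
Let $r\ge2$, $|b^\pm|\le C_0$ and $v:=b^+-b^->0$. There is $C=C(C_0)$ such that the following hold.
\begin{enumerate}
\item Suppose that $\tau(x_0)\le t<0$ and that, at time $t$, $B_r(x_0)\times\{b^+\}$ is covered from above and $B_r(x_0)\times\{b^-\}$ from below. Then
\[
\tau(x)\le t+\tfrac v\pi|x-x_0|+C\log r\quad\text{for }|x-x_0|\le r-C\log r\,.
\]
\item If $B_r(x_0)\subset\mathcal O$ and $u\ge t$ on $B_r(x_0)\times(b^-,b^+)$, then
\[
\tau(x_0)\ge t+\tfrac v\pi r-C\log r\,.
\]
\end{enumerate}
\end{lem}
\begin{proof}
For (2), compare with a pancake of width $v$ and radius less than $r$.

For (1), put $w:=(v+1/r)/\pi$ and
\[
\phi(y):=-w\log\cos\big((y-\tfrac12(b^++b^-))/w\big)\,.
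\]
Then $0\le\phi\le C\log r$ on $[b^-,b^+]$. Consider the compact sets
\[
O_d:=\{b^-\le y\le b^+,\ |x-x_0|\le(d+\phi(y))_+\}\,,
\]
lifted along horizontal segments from the vertical segment over $x_0$. Let $d=d(s)$ increase from $d(t+1)=-\max\phi$, with $\dot d=c/w$ while $d\le2nw$, and $\dot d=1/w-n/d$ afterwards.

We claim that $u<s$ on $O_{d(s)}$, and hence that the lift can be continued, for as long as $s\le0$ and $d+\max\phi<r$. Suppose that equality first occurs at time $s$. It cannot occur on the axis, or at $y=b^\pm$, or in the interior (as $Du\ne0$). So the flow touches the smooth lateral boundary. With $\theta:=(1+\phi'^2)^{-1/2}$, first contact gives $H\le\theta\dot d$. On the other hand, the principal curvatures of the barrier are $\theta/w$ and, with multiplicity $n-1$, $-\theta/|x-x_0|$. So $\kappa_n\ge\theta/w$, which by $|A|\le CH$ gives $H>c\theta/w$ if $c$ is small. If $d>0$, then also $H\ge\theta(1/w-(n-1)/d)$. This contradicts the choice of $\dot d$.

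Every $x$ with $|x-x_0|\le d(s)$ is therefore open, with $\tau(x)\le s$. Integrating the equation for $d$ proves (1).
\end{proof}

The same barriers apply to the limit flow, and recover the description of its squash-down given in \cite{BLT3}. By concavity of the arrival time, the sets $\overline\Omega_t/|t|$ decrease to a closed convex set $\Omega_*\subset\R^n\times\{0\}$ as $t\to-\infty$, and $\Omega_t+s\Omega_*\subset\Omega_{t-s}$.

\begin{lem}\label{lem:two}
We have $B_1\subset\Omega_*$, and there are distinct unit vectors $e_1,e_2$ such that $x\cdot e_j\le1$ on $\Omega_*$.
\end{lem}
\begin{proof}
If $x\notin\Omega_*$, the vertical line through $\ell x$ misses $\overline\Omega_{-\ell}$ for large $\ell$. If also $|x|<1$, the barrier $O_d$ reaches the origin before time zero, which is impossible. So $B_1\subset\Omega_*$.

Let $x\in\pd\Omega_*$ and suppose that $\dist(x,\pd(2\Omega_*))>1$. Then there are $x'\notin\Omega_*$ and $\e>0$ with $B_{1+\e}(x')\subset(2-\e)\Omega_*$. For large $\ell$, the set $\Omega_{-2\ell}$ contains a pancake centred at $\ell x'$, of radius $(1+\e/2)\ell$ and of width as close to $\pi$ as we like. So $\ell x'\in\Omega_{-\ell}$ for all large $\ell$, contradicting $x'\notin\Omega_*$.

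Thus the support function $h\ge1$ of $\Omega_*$ satisfies $2h(e)-x\cdot e\le1$ for some unit vector $e$, which forces $h(e)=x\cdot e=1$. If there were at most one unit vector with $h(e)=1$, then $\Omega_*$ would contain a half-space. The limit would then split off $\R^{n-1}$ and be a Grim hyperplane by fact (c).
\end{proof}

\subsection{The two sheets}

Fix a large constant $C_1$. Call $(x,y)\in\mathcal O\times[-a,a]$ an \emph{upper point} if $u(x,y')<u(x,y)+C_1a^2$ for all $y'\in[y,a]$. Define \emph{lower points} using $[-a,y]$.

\begin{lem}\label{lem:label}
Every point is upper or lower. If $\tau\ge t+C_1a^2$ on $D\subset\mathcal O$, then the upper and lower points divide $\{u\le t\}\cap(D\times[-a,a])$ into two disjoint, relatively open and closed sets.
\end{lem}
\begin{proof}
If $z$ and $z'$ lie on a vertical segment and $u(z')>u(z)$, then $z'$ is not in the exscribed ball at $z$. Since $\rho\le CH$, this gives $Du(z)\cdot(z'-z)\ge-C|z'-z|^2$.

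Suppose that $u\ge t':=u(z)+C_1a^2$ at some point above $z$ and at some point below $z$. Between $z$ and the nearest such point below, we have $\pd_yu\ge-2Ca$. So $u(z)\ge t'-4Ca^2$, which is false if $C_1>4C$. Finally, both conditions are open, and a point satisfying both has $\tau(x)<u(x,y)+C_1a^2$.
\end{proof}

Over such a set $D$, and for times up to $t$, we define
\[
f^+(x,t):=\min\{y:(x,y)\text{ is upper and }u(x,y)\le t\}\,,
\]
with value $a$ if there is no such $y$. We define $f^-$ as the corresponding maximum over lower points. The function $f^+$ is lower semicontinuous and nonincreasing in $t$, and $u>t$ strictly between $f^-$ and $f^+$. Points covered from above at time $t$ are upper, and points covered from below are lower. So $f^+$ lies below the former and above the latter. Statements about $f^+$ have obvious counterparts for $f^-$, which we use without comment.

\begin{lem}\label{lem:contact}
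Suppose that $f^+$ is defined on the balls and at the times below.
\begin{enumerate}
\item Let $t_0<t_1$, $P>0$ and $|b|+P\le C_0$. If $f^+(\cdot,t_0)\ge b$ and $f^+(\cdot,t_1)\ge b-P$ on $B_r(x_0)$, then
\[
f^+(x_0,t_1)\ge b-2nP(t_1-t_0)/r^2\,.
\]
\item Let $\ell\ge\ell_0$ and $|x_1|\le C_0\ell$. Suppose that $f^+(x_1,t)\le C_0$ and that $f^+(\cdot,t)\ge-C_0$ on $B_{\ell/C_0}(x_1)$. Let a smooth function touch $f^+(\cdot,t)$ from below at $x_1$, with gradient $\xi$, $|\xi|\le1$, and Hessian bounded by $P/\ell^2$. Suppose that
\[
R:=C\e P+\delta\ell^2\exp(C\e^{-q})
\]
is bounded independently of $i$. Then $\ell|\xi|\le C(C_0)(1+\sqrt R)$. Moreover, for each fixed $K$ and all large $i$, the points of $B_{K\ell}\times[-a,a]$ strictly above the paraboloid
\begin{equation}\label{eq:paraboloid}
y=f^+(x_1,t)+\xi\cdot(x-x_1)+6R|x-x_1|^2/\ell^2
\end{equation}
lie in the exscribed ball at the contact point and are covered from above at time $t$.
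\end{enumerate}
\end{lem}
\begin{proof}
The function $b-P(|x-x_0|^2+2n(t-t_0))/r^2$ is a subsolution of graphical mean curvature flow. It lies below $f^+$ at time $t_0$ and near $\pd B_r(x_0)$. By Lemma \ref{lem:label}, an interior contact would be a contact with the smooth flow $\{u=t\}$. So (1) follows from the maximum principle.

In (2), the contact point lies on $\{u=t\}$ and has $H\le CP/\ell^2$. So $\rho\le R/\ell^2$ there, by \eqref{eq:scaled}. The exscribed ball then contains the points which lie strictly above \eqref{eq:paraboloid} and at height at most $\ell^2/(4R)$ over the tangent plane.

The part of the ball in $B_{\ell/C_0}(x_1)\times[-a,a]$ is connected and lies in $\{u<t\}$, so it consists of upper points. Hence \eqref{eq:paraboloid} stays above $-C_0$ on $B_{\ell/C_0}(x_1)$. Evaluating it at distance $\ell\min(C_0^{-1},R^{-1/2})$ from $x_1$ bounds $\xi$.

The paraboloid is thus bounded on $B_{K\ell}$, while $a\to\infty$ and $a\le\ell^{1/4}$. So the ball contains the path from the contact point to $(x_1,a)$ and on to $(0,a)$. Its lift therefore takes $(0,a)$ to $z^+$, and convexity of the ball gives the covering.
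\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Choose $\vartheta\in(0,\frac1{100})$ with $\frac12|e_1+e_2|\le1-4\vartheta$, and put
\[
D(\ell,s):=B_{(1-s)\ell}(\ell e_1)\cup B_{(1-s)\ell}(\ell e_2)\,.
\]
The convex hull of $D(\ell,2\vartheta)$ contains the closed ball of radius $\vartheta\ell$ about the origin. This is where we use $e_1\ne e_2$.

We say that the scale $\ell$ is \emph{flat with error $\omega$} if there are $b^+\ge1$ and $b^-\le-1$ such that:
\begin{enumerate}
\item[(F1)] at time $-5\ell$, the points of $B_{5\ell}\times[-a,a]$ with $y>b^++\omega$ are covered from above, and those with $y<b^--\omega$ from below;
\item[(F2)] $-\frac52\ell\le\tau<0$ on $D(\ell,\vartheta)$;
\item[(F3)] $u\ge-3\ell$ on $D(\ell,2\vartheta)\times(b^-+\omega,b^+-\omega)$.
\end{enumerate}
Put $\ell_k:=(\frac32)^k\ell_0$. Let $\omega_k\in[0,\infty]$ be the least error at scale $\ell_k$, and let $b_k^\pm$ realize it. By \eqref{eq:iota} and Lemma \ref{lem:two}, if $a\to\infty$ slowly enough, then
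\[
\delta\ell_0^2\to0\,,\qquad\omega_0\to0\,,\qquad b_0^\pm\to\pm\tfrac\pi2\,,
\]
and there are points $x_0^j$ with $\tau(x_0^j)\le-\ell_0$ and $x_0^j/\ell_0\to e_j$.

Fix a small $\eta>0$. Let $k_*$ be the first index at which one of the inequalities
\begin{equation}\label{eq:stop}
\omega_k\le\eta\,,\qquad\delta\ell_k^2\le\eta\,,\qquad|b_k^\pm\mp\tfrac\pi2|\le\tfrac1{20}
\end{equation}
fails, and set $L:=\ell_{k_*}$. We will show that all three hold at $k_*$, which is a contradiction. We write $\chi$ for any quantity, independent of $i$, which tends to zero with $\eta$. The constants $C$ in the next two subsections do not depend on $\eta$ or $k$.

\subsection{The errors are summable}

Put $\e_k:=|\log(\delta\ell_k^2)|^{-4}+\ell_k^{-1/3}$.

\begin{lem}\label{lem:decay}
There is an integer $m=m(\vartheta)$ such that $\omega_k\le\frac14\omega_{k+m}+C\e_k$ whenever $k+m<k_*$.
\end{lem}
\begin{proof}
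Write $\ell=\ell_k$, $K=(\frac32)^m$, $\omega'=\omega_{k+m}$ and $t=-5K\ell$. By (F1) and (F2), the functions $f^\pm$ are defined on $D(\ell,\vartheta)$ and bounded by $2$ for times in $[t,-3\ell]$. Let $h$ be the least height above which all points over $B_{5\ell}$ are covered from above at time $t$, and put
\[
\mu(s):=h-\inf_{D(\ell,s)}f^+(\cdot,t)\in[0,4]\,.
\]

Let $\frac54\vartheta\le s<s+\sigma\le\frac32\vartheta$, with $\sigma\ge\ell^{-1/2}$, and let $x_0\in D(\ell,s+\sigma)$. We may assume that $\mu(s)>0$. The function $f^+(\cdot,t)+2\mu(s)|x-x_0|^2/(\sigma\ell)^2$ attains its minimum over $\overline B_{\sigma\ell}(x_0)$ at an interior point $x_1$. Apply Lemma \ref{lem:contact}(2) there, with
\[
R=C\e\sigma^{-2}\mu(s)+\delta\ell^2\exp(C\e^{-q})\,.
\]
Our choices of $\e$ and $\sigma$ below keep $R$ bounded.

Covered points avoid the region in (F3) at scale $K\ell$. So the paraboloid \eqref{eq:paraboloid} lies above $b^+_{k+m}-\omega'$ on $D(K\ell,2\vartheta)$, whereas $f^+(x_1,t)\le b_{k+m}^++\omega'$. There is $x\in D(K\ell,2\vartheta)$ with $\xi\cdot x\le-\vartheta K\ell|\xi|$. If $K\ge4/\vartheta$, evaluating at this point gives
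\[
\tfrac12\vartheta K\ell|\xi|\le2\omega'+CK^2R\,.
\]
On $B_{5\ell}$, the paraboloid is therefore at most $f^+(x_0,t)+C_2(\omega'/K+KR)$, where $C_2=C_2(\vartheta)$. Since $x_0$ was arbitrary,
\[
\mu(s+\sigma)\le C_2(\omega'/K+KR)\,.
\]

Fix $K\ge\max(8C_2,4/\vartheta)$. Choose $\e=\max(|\log(\delta\ell^2)|^{-1/(2q)},\ell^{-1})$ and $\sigma=C_3\sqrt\e$, with $C_3$ large. Then
\[
\mu(s+\sigma)\le\tfrac12\mu(s)+\tfrac18\omega'+C(\delta\ell^2)^{1/2}\,.
\]
Iterating $\lfloor\vartheta/(4\sigma)\rfloor$ times gives $\mu(\frac32\vartheta)\le\frac14\omega'+C\e_k$. (This is where the rate in Theorem \ref{thm:exscribed} is needed.) By Lemma \ref{lem:contact}(1), $f^+(\cdot,-3\ell)\ge h-\frac14\omega'-C\e_k$ on $D(\ell,2\vartheta)$. Take $b^+=h$, and argue in the same way for the lower sheet.
\end{proof}

Since $\delta\ell_k^2\le\eta$ for $k<k_*$, we have $\sum_{k<k_*}\sqrt{\e_k}\le\chi$ for large $i$. Lemma \ref{lem:decay} gives
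\begin{equation}\label{eq:sum}
\sum_{k<k_*}\sqrt{\omega_k+\e_k}\le\chi\,.
\end{equation}
Comparing (F1) at each of two consecutive scales with (F3) at the other gives $|b^\pm_{k+1}-b_k^\pm|\le\omega_k+\omega_{k+1}$. Hence
\begin{equation}\label{eq:b}
|b_k^\pm\mp\tfrac\pi2|\le\chi\quad\text{for all }k<k_*\,.
\end{equation}

\subsection{The two fronts persist}

\begin{lem}\label{lem:persist}
For $j=1,2$ and $k\le k_*$, there are points $x_k^j$ with $\tau(x_k^j)\le-\ell_k$ and $|x_k^j/\ell_k-e_j|\le\chi$.
\end{lem}
\begin{proof}
Drop the index $j$. Put $c_k:=\pi/(b_k^+-b_k^-)$ and $\zeta_k:=\omega_k+\e_k$. Suppose that $k<k_*$ and that $x_k$ has been found within $\vartheta\ell$ of $\ell e_j$, where $\ell=\ell_k$. We claim that, for a large constant $C_4$, there is $x_{k+1}$ with $\tau(x_{k+1})\le-\frac32\ell$ and
\begin{equation}\label{eq:up}
|x_{k+1}-x_k|\le r:=(c_k+C_4\zeta_k)\tfrac\ell2\,.
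\end{equation}
If not, then $f^\pm$ are defined on $B_r(x_k)\subset D(\ell,2\vartheta)$ up to the time $t:=-\frac32\ell-C_1a^2$. By (F3) and the definition of upper points, $f^+(\cdot,-4\ell)\ge b_k^+-\omega_k$ there. By (F1), $f^+(\cdot,t)\ge-2$. Lemma \ref{lem:contact}(1), applied on balls of radius $\ell^{2/3}$, then shows that
\[
u>t\quad\text{on}\quad B_{r-\ell^{2/3}}(x_k)\times(b_k^-+C\zeta_k,\,b_k^+-C\zeta_k)\,.
\]
For $C_4$ large, Lemma \ref{lem:speed}(2) gives $\tau(x_k)>-\ell$, a contradiction. This proves the claim.

On the other hand, since $\tau(0)=0$, Lemma \ref{lem:speed}(1) and (F1) give
\begin{equation}\label{eq:down}
|x_{k+1}|\ge(c_k-C\zeta_k)\ell_{k+1}\,.
\end{equation}
Let $p_k:=x_k/\ell_k$ and $\alpha_k:=(|p_k|-c_k)_+$. Then $p_{k+1}=\frac23p_k+\frac13p'$, where $|p'|\le c_k+C\zeta_k$ by \eqref{eq:up}. So
\[
\alpha_{k+1}\le\tfrac23\alpha_k+C(\zeta_k+\zeta_{k+1})\quad\text{if }k+1<k_*\,.
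\]
Moreover, \eqref{eq:down} and the identity $|p_{k+1}|^2=\frac23|p_k|^2+\frac13|p'|^2-\frac29|p_k-p'|^2$ give
\[
|p_{k+1}-p_k|\le C\sqrt{\alpha_k+\zeta_k}\,.
\]
By \eqref{eq:sum} and $\alpha_0\to0$, these increments have sum at most $\chi$. For $\eta$ small, the induction therefore continues up to $k_*$.
\end{proof}

\subsection{The limit at scale $L$}

Fix $\eta$ so that the quantities $\chi$ are small compared with $\vartheta$. Pass to a subsequence along which $\delta L^2\to\beta\in[0,\infty)$. In this subsection and the next, $\mathsf x=x/L$ denotes the rescaled horizontal variable. The vertical variable is not rescaled.

\begin{prop}\label{prop:limit}
Along a subsequence, the functions $\pi\tau(L\mathsf x)/L$ converge locally uniformly to a function $U$ with $U(0)=0$ and $\cH=\{U<0\}\neq\emptyset$. There are smooth functions $F^\pm$ on $\cH$ with the following properties.
\begin{enumerate}
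\item If $D\Subset\cH$ is a ball and $\mathsf t<\inf_DU$, then $f^\pm(L\mathsf x,L\mathsf t/\pi)\to F^\pm(\mathsf x)$ locally uniformly in $D$.
\item With $v:=F^+-F^-$, the pair $(U,v)$ is an ancient front. It satisfies $v\le C(1+|\mathsf x|^2)$ and $\Delta v\le-2\beta$.
\item Suppose that $\beta=0$, and let $\mathsf x_1\in\cH$. At any time $L\mathsf t/\pi$ with $\mathsf t<U(\mathsf x_1)$, there are exscribed balls which, over compact sets and up to an error $o(1)$, cover the region above the tangent plane of $F^+$ at $\mathsf x_1$. The same holds below $F^-$. In particular, $F^+$ and $-F^-$ lie below their tangent planes on all of $\cH$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Bounds at early times.} The scale $\ell=\frac23L$ is flat. So $f^+\ge-2$ on $B_{\ell/2}(\ell e_1)$ at times up to $-3\ell$, and $f^+\le2$ there at time $-3\ell$. By Lemma \ref{lem:contact}(1), there is a constant $s_0>0$ such that $f^+(\cdot,-s_0L^2)<3$ at some point of $B_{\ell/4}(\ell e_1)$. Touch $f^+$ from below by a paraboloid centred at this point and apply Lemma \ref{lem:contact}(2). Doing the same for $f^-$, we find that, over any compact set and for large $i$,
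\begin{equation}\label{eq:global}
\{|y|>C(1+|\mathsf x|^2)\}\quad\text{is covered at time }-s_0L^2\,.
\end{equation}

\emph{The opening time.} By \eqref{eq:global} and Lemma \ref{lem:speed}(1),
\[
\tau(L\mathsf x')\le\max(\tau(L\mathsf x),-s_0L^2)+CL|\mathsf x'-\mathsf x|+o(L)
\]
on compact sets. Taking $\mathsf x'=0$ shows that $\tau/L$ is locally bounded. So a subsequence converges to a locally Lipschitz limit $U$. By Lemma \ref{lem:persist}, $\cH\ne\emptyset$.

\emph{The sheets.} Let $D$ and $\mathsf t$ be as in (1). Then $f^\pm$ are defined on $LD$ for times in $[-s_0L^2,L\mathsf t/\pi]$, and are bounded by \eqref{eq:global}. Let $x_0/L$ lie in a compact subset of $D$. For large $P$, the function $f^+(\cdot,t)+P|x-x_0|^2/L^2$ has a minimum within distance $CP^{-1/2}L$ of $x_0$. Apply Lemma \ref{lem:contact}(2), with $R\le C\e P+C(\e)$. It shows that the points over $B_{P^{-1/2}L}(x_0)$ with
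\[
y>f^+(x_0,t)+C\sqrt{(1+R)/P}
\]
are covered from above. The last term is arbitrarily small if we take first $\e$ small and then $P$ large. So the functions $f^+(L\mathsf x,L^2s)$ are asymptotically equicontinuous in $\mathsf x$. By Lemma \ref{lem:contact}(1), the same is true in $s$.

A subsequence thus converges, uniformly up to the final time on compact subsets of $D$, to a continuous function $F^+(\mathsf x,s)$, $-s_0\le s\le0$. Everything above its graph is covered, up to an error $o(1)$. So the upper part of $\{u=t\}$ converges to this graph.

Suppose that a smooth function touches $F^+$ strictly from one side. Then a nearby vertical translate of its graph, in the original variables, touches the flow, with slope $O(1/L)$. Hence $F^+$ is a viscosity solution of the heat equation. It is therefore smooth in $D$, up to $s=0$. Since $H\ge\delta$, we have $\Delta F^+=\pd_sF^+\le-\beta$.

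The definition of $f^\pm$ does not involve $D$ or $\mathsf t$. A diagonal argument thus defines $F^\pm:=F^\pm(\cdot,0)$ on $\cH$ and proves (1). We have $v\ge0$, because no point of $\{u\le t\}$ is both upper and lower. The bounds on $v$ and $\Delta v$ in (2) follow.

\emph{The eikonal equation.} Lemma \ref{lem:speed}(1), applied on small balls, gives $|DU|\le v$ in $\cH$. On each component of $\cH$, the superharmonic function $v$ is positive or identically zero. In the latter case $U$ is a negative constant on the component, which is then all of $\R^n$. This contradicts $U(0)=0$, so $v>0$.

By (1) and Lemma \ref{lem:speed}(2),
\[
\min_{\overline B_r(\mathsf x)}U\le U(\mathsf x)-(v(\mathsf x)-Cr)\,r
\]
for small $r$, uniformly on compact subsets of $\cH$. Repeatedly move to a minimum point, and let $r\to0$. Since the negative sublevel sets of $U$ are closed subsets of $\R^n$ contained in $\cH$, we obtain a curve $\gamma:[0,\infty)\to\cH$ from any given point, with $|\gamma'|\le1$ and $(U\circ\gamma)'\le-v$. As $|DU|\le v$, it is a ray. This proves (2).

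\emph{Tangent planes.} Touch $F^+$ strictly from below at $\mathsf x_1$ by a paraboloid. The corresponding contact points with $f^+$ converge to $\mathsf x_1$. If $\beta=0$, we can apply Lemma \ref{lem:contact}(2) at these points with $R\to0$. This proves (3).
\end{proof}

\subsection{Conclusion}

Since $n\le9$, Theorem \ref{thm:front}(1) shows that $\beta=0$. Theorem \ref{thm:front}(2) then applies to $(U,v)$.

By Lemma \ref{lem:persist}, there are points $\mathsf x^j$ with
\begin{equation}\label{eq:points}
|\mathsf x^j-e_j|\le\chi\quad\text{and}\quad U(\mathsf x^j)\le-\pi\,.
\end{equation}
By (F1) at scale $\frac23L$, \eqref{eq:b} and Lemma \ref{lem:speed}(1), the function $\max(U,-3\pi)$ is $\pi(1+\chi)$-Lipschitz on $B_3$. Since $U(0)=0$,
\begin{equation}\label{eq:Lip}
U\text{ is $\pi(1+\chi)$-Lipschitz on }B_{5/2}\,.
\end{equation}

Suppose that all rays have the same initial direction $e$. Then $U\le-\pi$ on the half-spaces $\{\mathsf x\cdot e\ge\mathsf x^j\cdot e\}$. But $\min_je_j\cdot e\le\frac12|e_1+e_2|\le1-4\vartheta$, so one of them contains a point of norm at most $1-3\vartheta$. This contradicts \eqref{eq:Lip} and $U(0)=0$.

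So $v$ is constant. By Proposition \ref{prop:limit}(3), there are $b^\pm\in\R$ and $\xi\in\R^n$ such that
\[
F^\pm=b^\pm+\xi\cdot\mathsf x\quad\text{on }\cH\,.
\]
The ball $B_{1/4}(e_1)$ lies in $\cH$. There $|F^\pm\mp\frac\pi2|\le\chi$, by flatness at scale $\frac23L$. Hence $|b^\pm\mp\frac\pi2|\le\chi$.

We claim that $\xi=0$. For any fixed large $K$, consider the two exscribed balls of Proposition \ref{prop:limit}(3) at time $-KL$. They contain the vertical segments from $(0,\pm3)$ to $(0,\pm a)$, so their lifts agree with $\iota$ there. After a rotation through an angle $O(1/L)$, they contain the sets \eqref{eq:layers} with $r=KL$. Thus $KL$ is admissible, and so $\Lambda/L\to\infty$.

Now $\cH$ contains a half-space through $\mathsf x^1$. If $\xi\ne0$, then $F^+=3$ or $F^-=-3$ at some $\mathsf x\in\cH$; say $F^+(\mathsf x)=3$. The upper exscribed ball contains $(0,3)$ and $(L\mathsf x,\frac72)$. So the lift of $B_{\Lambda/2}\times(2,4)$ agrees with that of $\mathcal O\times[-a,a]$ at $(L\mathsf x,\frac72)$, and hence at $(L\mathsf x,\frac52)$. This gives $u(L\mathsf x,\frac52)<-\Lambda/2$. But this point lies between the sheets, so $u(L\mathsf x,\frac52)\ge-CL$ by Proposition \ref{prop:limit}(1). This contradiction proves the claim.

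The scale $L$ is therefore flat, with heights $b^\pm$ and with error tending to zero. Indeed, (F1) follows from Proposition \ref{prop:limit}(3), (F2) from \eqref{eq:points} and \eqref{eq:Lip}, and (F3) from Proposition \ref{prop:limit}(1). Comparing (F1) with (F3) shows that $b_{k_*}^\pm\to b^\pm$. Since also $\delta L^2\to0$, all three inequalities \eqref{eq:stop} hold at $k_*$ for large $i$. This contradiction proves the first assertion of Theorem \ref{thm:main}.

For the second assertion, let an arbitrary limit flow be given. It satisfies $A\ge0$ by \eqref{eq:convexity}. If $A$ has rank at most one at all times, the strong maximum principle splits off $\R^{n-1}$. Otherwise $A$ has rank at least two at all times after some $t_1\ge-\infty$, which we take to be minimal. By Sacksteder's theorem \cite{Sa60}, these time slices are the embedded boundaries of convex sets $\Omega_t$.

Suppose that $t_1$ is finite. Then the slice at time $t_1$ contains an affine $(n-1)$-plane. The convex set $\bigcup_{t>t_1}\Omega_t$ is thus invariant under translations along this plane. By comparison with shrinking spheres, so is $\Omega_t$ for $t$ slightly greater than $t_1$, which contradicts the rank condition. So the limit flow is convex. It is not a Grim hyperplane, and hence it is noncollapsing.\qed

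\end{document}
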